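# THE COMPLEXITY OF MULTIPLE-PRECISION ELEMENTARY FUNCTIONS

Claude

*Autonomous unpublished manuscript*

> We show that a multitape Turing machine can compute $n$ bits of $\pi$, $\exp x$, $\log x$, $\sin x$ and the other elementary functions in time $O(n\log n\,(\log\log n)^2)$. This improves the bound $O(M(n)\log n)$ given by the arithmetic-geometric mean, for every known bound on the multiplication time $M(n)$. The proof uses a representation of numbers in which a rounded multiplication takes time $O(n(\log\log n)^2)$. Conversion to and from binary is needed only at the ends of a computation.

## 1. Introduction

Let $M(n)$ be the time needed to multiply $n$-bit integers. Brent [1, Theorem 6.2] proved that $\exp$ and $\sin$ can be evaluated to $n$ bits in time $O(M(n)\log^2 n)$. The arithmetic-geometric mean (AGM) soon reduced this to

$$O(M(n)\log n) \tag{1.1}$$

for $\pi$ and all the elementary functions (Brent [2], Salamin [3]). See [4] for a survey, and [5] for methods with precomputed tables.

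As far as we know, later improvements in the order of growth have all come from $M(n)$. Harvey and van der Hoeven [6] proved that $M(n)=O(n\log n)$. A recent preprint of OpenAI [7] gives $M(n)=O(n(\log n)^{1-\kappa})$ with $\kappa=2^{-182}$. Ye and Ye [8, Remark 1] list subsequent values of $\kappa$, the largest being a claimed $1/2-o(1)$. Even with that value, (1.1) is $n(\log n)^{3/2+o(1)}$.

Our main result, Theorem 7.1, replaces (1.1) by

$$O\big(n\log n\,(\log\log n)^2\big). \tag{1.2}$$

The bound (1.1) would match this only if $M(n)=O(n(\log\log n)^2)$. We do not use [7] or its successors. As in [1], time is measured on a deterministic multitape Turing machine, and all precomputation is counted.

Fourier transforms make multiplication a pointwise operation, but one normally has to transform back in order to propagate carries. We factor the Fourier matrix as $UH$, where $H$ has integer entries and $U$ is cheap to apply. Since $H$ is integral, carries can be propagated without inverting it. Thus the expensive factor $H$ is not needed between successive multiplications.

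Sections 2 and 3 construct this factorization. The matrix $H$ is built from the polynomial transforms of Nussbaumer and Quandalle [9], and $U$ from Gaussian interpolation in the manner of Dutt and Rokhlin [10]. These two tools were combined for a different purpose in [6], and [7] also avoids sorting by leaving transforms in a permuted order. For polynomials over finite fields, where there are no carries, arithmetic on tables of values is developed in [11].

Section 4 deduces fast arithmetic on cyclotomic integers with long coefficients. This is efficient only when the degree of the field is large, so in Section 5 we approximate a complex number by one conjugate of a cyclotomic integer. Such approximations were studied in small degree by Games [12]. Our reduction step is modelled on Barrett's [13]. Our conversions adapt the root-squaring recursion of Bostan and Mori [14] and Bernstein's scaled remainder trees [15].

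Section 6 treats long chains of operations, and Section 7 applies the result to the AGM formula of Sasaki and Kanada [16]. We believe that the method of carrying, and Theorems 3.1, 5.1, 6.1 and 7.1, are new.

The following known results are used freely.

* Integer multiplication takes time $O(n\log n)$ [6]. By Kronecker substitution, polynomials with $W$ coefficients of $p\ge\log W$ bits can be multiplied in time $O(Wp\log(Wp))$.
* Division and square roots take time $O(n\log n)$, and elementary functions $O(n\log^2n)$ [2, 6].
* A discrete Fourier transform of length $s$, to $P\ge\log s$ bits, takes time $O(sP\log(sP)+P\log^2P)$ by Bluestein's reduction to a polynomial product (see [17]).
* From a basis of an integer lattice of rank $s$ and covolume $\Delta$, a nonzero vector of length at most $2^{(s-1)/4}\Delta^{1/s}$ can be found in polynomial time [18].

We write $\lg=\log_2$ and $\mathbf e(x)=\exp(2\pi\mathrm ix)$. A *pass* is a linear-time scan of the data. The size parameters $p$, $\ell$ and $n$ are assumed to be sufficiently large.

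## 2. Shifting the nodes of a Fourier transform

**NOTATION.** An *entry* is a complex fixed-point number of $O(p)$ bits. Let $r$ be a power of two, $u$ an odd residue modulo $r$, $w$ its inverse, and $\omega=\mathbf e(u/r)$. For $x\in\mathbb C^r$ put

$$\hat x_k=\sum_{j=0}^{r-1}x_j\omega^{jk}.$$

We consider arrays of entries with $r$ rows, indexed modulo $r$, and $v$ columns. They are stored by rows, and $rv\le2^p$. To *apply the multiplier* $g\in\mathbb C^r$ is to replace every column $\hat x$ by $\widehat{gx}$, where $(gx)_j=g_jx_j$. If $g_j=\sum_lc_l\,\mathbf e(lj/r)$, then

$$\widehat{gx}_k=\sum_lc_l\,\hat x_{k+lw}. \tag{2.1}$$

The first lemma shows that an arbitrary stride $w$ causes no difficulty on tapes.

**Lemma 2.1.** *Let $W\le r$ be a power of two with $W=p^{O(1)}$. If $l$ runs over $W$ consecutive integers and the $c_l$ are given entries, then (2.1) can be evaluated for the whole array in time $O(rvp\log p)$.*

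**Proof.** After a cyclic rotation of the rows we may suppose that $0\le l<W$. As $w$ is odd, each row index has exactly two expressions

$$k\equiv k_0+lw\pmod r,\qquad 0\le k_0<r,\quad W\mid k_0,\quad 0\le l<2W.$$

Make two copies of the entry in row $k$ and column $t$, and tag them with the corresponding triples $(k_0,t,l)$. This costs $O(p\log p)$ per entry.

Sort stably on $l$, in $O(\log W)$ passes. For fixed $l$, the map $k\mapsto k_0$ is a translation modulo $r$. Hence one rotation of each of the $2W$ lists puts it in increasing order of $(k_0,t)$. Merge the lists by $(k_0,t,l)$, in $O(\log W)$ passes.

For each $(k_0,t)$, the entries in rows $k_0+lw$, $0\le l<2W$, are now adjacent. One polynomial product, costing $O(Wp\log p)$, gives the $W$ outputs with $0\le l<W$. Return these to their places by splitting on $l$, rotating and merging as before. ∎

**Lemma 2.2.** *There is an absolute constant $c_1\ge3$ such that, for $\theta\in[-1,1]$ with at most $p$ fractional bits, the multiplier $g_j=\mathbf e(\theta j/r)$, $0\le j<r$, can be applied with error at most $2^{-p}$ in time $O(rvp\log p+p^{c_1})$.*

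**Proof.** Let $K$ be the least power of two with $K\ge p^3$, and put $\delta=1/(8K)$ and $\tau=\delta/p$. Let $W$ be the least power of two exceeding $4p/\tau$, so $W=O(p^5)$. If $r\le W$, compute all $r$ Fourier coefficients of $g$ and use Lemma 2.1. Suppose now that $r>W$.

Call a quantity *negligible* if it is $O(2^{-p^2})$. For $a=1,3$ put

$$\chi_a(\xi)=\tau^{-1}\int_{a\delta}^{1-a\delta}\exp\big(-\pi(\xi-t)^2/\tau^2\big)\,dt .$$

At distance at least $\delta$ from the ends of $[a\delta,1-a\delta]$, this differs negligibly from the indicator function of that interval. Poisson summation gives

$$\sum_{q\in\mathbb Z}\mathbf e(\theta(\xi+q))\,\chi_a(\xi+q)=\sum_{l\in\mathbb Z}c_l\,\mathbf e(l\xi),\qquad c_l=\exp\big(-\pi\tau^2(l-\theta)^2\big)\int_{a\delta}^{1-a\delta}\mathbf e((\theta-l)t)\,dt .$$

For $0\le\xi<1$, the terms with $q\ne0$ have negligible sum, as do those with $|l|>2p/\tau$. The remaining $c_l$ can be computed in time $p^{O(1)}$. Using this formula for the given $\theta$ and for $\theta=0$, Lemma 2.1 lets us apply the three multipliers

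$$g_j\chi_1(j/r),\qquad B_j=1-\chi_1(j/r),\qquad C_j=1-\chi_3(j/r).$$

Since $g=g\chi_1+gB$, it remains to apply $gB$.

The set $I=[0,4\delta r)\cup[r-4\delta r,r)$ contains exactly one member $j^*$ of each residue class $j$ modulo $r/K$. Both $B$ and $C$ are negligible outside $I$, and $(1-C)B$ is negligible everywhere.

Apply $B$, obtaining $\hat y$ with $y=Bx$, and keep only the rows whose index is divisible by $K$. They form the transform, of length $r/K$ and with root $\omega^K$, of

$$y^\circ_j=\sum_{j'\equiv j\ (\mathrm{mod}\ r/K)}y_{j'} .$$

Invert this transform, multiply $y^\circ_j$ by $Kg_{j^*}$, and transform again. Put the results back in the rows divisible by $K$, with zeros elsewhere. The array now holds the length-$r$ transform of the periodic sequence $g_{j^*}y^\circ_j$. Finally apply $C$.

For $j\in I$, we have $j^*=j$, and $y_j^\circ$ differs from $y_j$ only by terms with indices outside $I$. For $j\notin I$, both $C_j$ and $B_j$ are negligible. In either case

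$$C_jg_{j^*}y_j^\circ-g_jB_jx_j=O\big(2^{-p^2+O(p)}\big).$$

So we have applied $gB$. All operators used have norm $2^{O(p)}$, so $O(p)$ working bits suffice.

The short transforms involve $rv/K$ entries. Radix-two algorithms cost $O(p^3)$ per entry, even if every root of unity is computed afresh. Their total cost is therefore $O(rv)$. ∎

## 3. A Hadamard representation of polynomials

Let $N$ be a power of two with $2^{\ell/3}\le N\le2^\ell$, and let $R=\mathbb Z[z]/(z^N+1)$. We write $\|X\|$ for the largest absolute value of a coefficient. In this section all elements have $\|X\|\le2^{O(\ell)}$. For $m\mid N$, let $R_m=\mathbb Z[z^{N/m}]$. This is a cyclotomic ring of degree $m$, and $R_1=\mathbb Z$.

**Definition 3.1.** A *schedule* is a sequence of powers of two $r_1,\dots,r_D\ge2$, with product $N$, such that $r_i\le\min(2m_{i-1},r_D)$. Here $m_i=r_1\cdots r_i$ and $m_0=1$.

Fix a schedule, and put $y_i=z^{N/m_i}$ and $\eta_i=z^{2N/r_i}$. Then $\eta_i\in R_{m_{i-1}}$ and $\eta_i^{r_i/2}=-1$. Define $S_i:R_{m_i}\to(R_{m_{i-1}})^{r_i}$ by

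$$S_i\Big(\sum_{j<r_i}y_i^jY_j\Big)=\Big(\sum_{j<r_i}\eta_i^{jk}Y_j\Big)_{0\le k<r_i},\qquad Y_j\in R_{m_{i-1}}. \tag{3.1}$$

Apply $S_D$ to $X\in R$, then $S_{D-1}$ to each component, and so on down to $S_1$. The result is an integer vector $HX$ indexed by $(k_1,\dots,k_D)$. We store it in lexicographic order, with $k_1$ most significant.

**Lemma 3.1.** *The matrix $H$ has entries $\pm1$, and $H^{\mathsf T}H=NI$. The conversions between $X$ and $HX$ take time $O(N\ell^2)$.*

**Proof.** The map $S_i$ sends a monomial to one signed monomial in each component, which proves the first claim. Multiplication by $\eta_i$ is a signed permutation, and $\sum_k\eta_i^{jk}=0$ for $0<j<r_i$. Hence $S_i^{\mathsf T}S_i=r_iI$.

To apply $S_i$, separate the $Y_j$ into contiguous blocks and use a radix-two transform, whose multiplications are signed rotations of blocks. This takes $O(\log r_i)$ passes. A final sort of the indices takes $O(\ell)$ passes. The inverse is computed by reversing these steps. ∎

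The next lemma is what allows us to carry without inverting $H$.

**Lemma 3.2.** *Let $T=2^{O(\ell)}$ be a power of two. From $HX$ we can compute, in time $O(N\ell)$:*

*(a) $HQ$ for some $Q\in R$ with $\|X/T-Q\|\le N/2$;*

*(b) $HY$, if $Y\equiv X\pmod T$ and $2N\|Y\|<T$.*

**Proof.** For (a), round $HX/(NT)$ to a nearest integer vector $a$, and let $Q=H^{\mathsf T}a$. Then $HQ=Na$, and

$$X/T-Q=H^{\mathsf T}\big(HX/(NT)-a\big)$$

has coefficients at most $N/2$ in absolute value. For (b), $HY$ is the vector of least absolute residues of $HX$ modulo $T$. ∎

For a power of two $E$ with $2\le E\le N$, the *mask* $\mu_E$ retains the terms in $z^e$ with $(e\bmod E)<E/2$ and deletes the others.

**Theorem 3.1.** *From $HX$ and $HY$ we can compute $H(X\pm Y)$, $H(XY)$, $H(z^eX)$ and, if $E\le2N/r_D$, also $H\mu_EX$. The results are exact, and the time is*

$$O\big(N\ell\,(D+\log\ell)\log\ell\big). \tag{3.2}$$

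**Proof.** Addition and subtraction are trivial. Let $p$ be a sufficiently large constant multiple of $\ell$. If $r_D<p^{c_1}$, then $D=\Omega(\ell/\log\ell)$. In that case (3.2) allows us to recover the coefficients by Lemma 3.1 and operate on them. Assume that $r_D\ge p^{c_1}$.

We label the roots of $y^{m_i}+1$ by tuples $(k_1,\dots,k_i)$. The empty tuple labels $-1$. Suppose that $(k_1,\dots,k_{i-1})$ labels $\beta=\mathbf e(u/(2m_{i-1}))$, with $u$ odd and $0<u<2m_{i-1}$. Evaluation at $y_{i-1}=\beta$ sends $\eta_i$ to $\omega=\mathbf e(u/r_i)$. Let $(k_1,\dots,k_i)$ label $\mathbf e(u/(2m_i))\,\omega^{k_i}$. As $k_i$ varies, this runs through the $r_i$-th roots of $\beta$. The number $u$ belonging to any label can be found with $O(D)$ multiplications of $O(\ell)$-bit integers.

Let $V_i$ be the array obtained by applying $S_D,\dots,S_{i+1}$ to $X$, and evaluating each component at these roots. Thus $V_0=HX$, while $V_D$ lists the values of $X$ at the roots of $z^N+1$.

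Fix all indices except $k_i$. Write the relevant component as $\sum_jy_i^jY_j$, and let $x_j=Y_j(\beta)$. By (3.1), the entries of $V_{i-1}$ and $V_i$ with $k_i=k$ are respectively

$$\sum_jx_j\omega^{jk}\qquad\text{and}\qquad\sum_j\mathbf e(\theta j/r_i)\,x_j\omega^{jk},\qquad\text{where }\theta=\frac{u}{2m_{i-1}}. \tag{3.3}$$

The entries with a given prefix $(k_1,\dots,k_{i-1})$ form a contiguous array with $r_i$ rows and at least $r_D\ge p^{c_1}$ entries. By Lemma 2.2 we can therefore pass from $V_{i-1}$ to $V_i$, or back using $-\theta$, in time $O(N\ell\log\ell)$. These maps are unitary, so their errors merely add.

To multiply, compute $V_D$ for both factors, multiply pointwise and return to $V_0$. The exact answer is an integer vector, so for large enough $p/\ell$ it is recovered by rounding. For $z^eX$, compute the values of $z^e$ directly, at cost $O(\ell(D+\log\ell)\log\ell)$ each.

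For the mask, choose $i$ with $N/m_i<E\le N/m_{i-1}$, and put $r'=Em_i/N$. If $i'>i$, the mask acts separately on the $Y_j$ in (3.1) for $S_{i'}$. It also commutes with $\eta_{i'}$, because $E$ divides $2N/r_{i'}$. Hence it commutes with $S_D,\dots,S_{i+1}$. On $V_{i-1}$ it is therefore the multiplier which retains the $x_j$ with $(j\bmod r')<r'/2$.

Write $k=k'+(r_i/r')k''$ with $0\le k'<r_i/r'$. Then

$$\sum_jx_j\omega^{jk}=\sum_{j'<r'}\Big(\sum_{j\equiv j'\ (\mathrm{mod}\ r')}x_j\omega^{jk'}\Big)\,\mathbf e(uj'k''/r').$$

Regard $k''$ as the row index, and $k'$ as part of the column index. We must then apply the indicator of $[0,r'/2)$ as a multiplier of length $r'$.

Let $g^\pm$ be the multipliers of Lemma 2.2 of length $r'$, with $\theta=\pm\frac12$. The product $\mathrm i\,g^+_j\,g^-_{(j+r'/2)\bmod r'}$ equals $1$ for $j<r'/2$ and $-1$ otherwise. A cyclic shift of $j$ by $r'/2$ just changes the signs of the odd rows. So two uses of Lemma 2.2 give the mask. Return to $V_0$ and round. ∎

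We shall also need to double $N$ without inverting $H$.

**Lemma 3.3.** *Suppose that $m_i=s$ for some $i<D$, and $r_D\le s$. Insert a radix $2$ after $r_i$, obtaining a schedule for $2N$ with matrix $\tilde H$ and variable $\tilde z$. Identify $t=z^{N/s}$ with $\tilde z^{2N/s}$. If*

$$X=\sum_{e<N/s}z^eX^{(e)}(t),\qquad \tilde X=\sum_{e<N/s}\tilde z^{\,e}X^{(e)}(t),$$

*then $\tilde H\tilde X$ can be computed from $HX$ in time $O(N\ell)$.*

**Proof.** For $i'>i$, the root $\eta_{i'}$ is $t^{2s/r_{i'}}$ in both rings. So these stages give the same components $Y\in R_s$ for $X$ and for $\tilde X$. The inserted stage sends $Y$ to $(Y,Y)$, and the remaining stages agree. It therefore suffices to write out twice each block of $HX$ with fixed $(k_1,\dots,k_i)$. ∎

For $1\le a\le\frac12\lg N$ we define a schedule $\mathcal S_a$ as follows. First take $\lg m_i=\min(a,2^i-1)$ until $m_i=2^a$. Next take one radix $2^{(\lg N)\bmod a}$, omitted if it is $1$. Finish with radices equal to $2^a$. This schedule has

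$$r_D=2^a,\qquad D=O(\ell/a+\log\ell). \tag{3.4}$$

## 4. Cyclotomic integers with long coefficients

In Sections 4 and 5, $n$ is a power of two with $2^{\ell/2}\le n\le2^\ell$. Let $b$ be the least power of two with $b\ge4\ell$, and put

$$T=2^b,\qquad N=256n/b .$$

Thus $N\ell=O(n)$, $4N\le n$ and $T\ge n^4$.

Let $m\le n^{1/5}$ be a power of two, $E=N/m$ and $t=z^E$. Every $X\in R$ is uniquely $\sum_{0\le e<E}z^eX^{(e)}$ with $X^{(e)}\in R_m=\mathbb Z[t]$. Its *value at level $m$* is

$$\langle X\rangle=\sum_{e<E}T^eX^{(e)}\in R_m .$$

Its *length* is the least $L$ such that $X^{(e)}=0$ for $e\ge L$. If the lengths of $X$ and $Y$ have sum at most $E$, then $\langle XY\rangle=\langle X\rangle\langle Y\rangle$.

**Definition 4.1.** A *numeral* for $\alpha\in R_m$ is an $X$ of length at most $E/4$, with $\|X\|\le2NT$ and $\langle X\rangle=\alpha$. It is stored as $HX$.

An element with $\|\alpha\|\le2^{32n/m}=T^{E/8}$ is turned into a numeral by writing its coefficients in base $T$ and applying $H$. By Lemma 3.1 this takes time $O(n\ell)$. So does the reverse conversion, and so does a change of schedule.

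**Lemma 4.1.** *Suppose that $r_D\le m$. Each of the following operations on numerals takes time $O(n(D+\log\ell)\log\ell)$.*

*(a) Form $\alpha\pm\beta$ or $\alpha\beta$, if the result has coefficients at most $2^{32n/m}$ in absolute value.*

*(b) Given a multiple $d$ of $b$ with $0<d\le32n/m$, find $q,\rho\in R_m$ with $\alpha=2^dq+\rho$ and $\|\rho\|\le n2^d$.*

*(c) If $\alpha=\alpha_0+t\alpha_1$ with $\alpha_0,\alpha_1\in R_{m/2}$, form the conjugate $\alpha'=\alpha_0-t\alpha_1$ at level $m$, and the even part $\alpha_0$ at level $m/2$.*

*(d) Pass from level $m/2$ to level $m$, for $\alpha\in R_{m/2}$ with $\|\alpha\|\le2^{32n/m}$.*

**Proof.** Theorem 3.1 provides $\mu_E$ and $\mu_{2E}$. Conjugation by a power of $z$ translates a mask. Any interval of at most $E/2$ residues modulo $E$ is the intersection of two translates of $[0,E/2)$. Hence $O(1)$ operations select the terms whose exponents lie in any given interval modulo $E$. The same holds modulo $2E$.

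In particular, we can write $X=X_0+z^LX_1$ with $X_0$ of length at most $L$. If $\|X\|\le2NT$, then

$$\langle X\rangle=\langle X_0\rangle+T^L\langle X_1\rangle,\qquad\|\langle X_0\rangle\|\le4NT^L. \tag{4.1}$$

Taking $L=d/b$ proves (b). Part (c) follows by forming $2\mu_{2E}X-X$ and $\mu_{2E}X$.

For (a), first form the sum, difference or product $X$ of the numerals. It has length less than $E/2$, and $\|X\|\le4N^3T^2\le T^3$. Take $Q$ from Lemma 3.2(a), and delete its terms beyond the length of $X$. This preserves $\|X/T-Q\|\le N/2$. The *carry*

$$X\leftarrow X-TQ+zQ \tag{4.2}$$

preserves the value and increases the length by at most one. The new norm is at most $\|X\|/T+NT$. After two carries, $\|X\|\le2NT$.

It remains to shorten $X$. Use (4.1) with $L=E/8$, and put $Y=\langle X_1\rangle\in R_m\subset R$. By hypothesis $\|\langle X\rangle\|\le T^L$, so $\|Y\|\le4N+1$. Also $Y\equiv X^{(L)}\pmod T$. We select $X^{(L)}$ and recover $HY$ by Lemma 3.2(b). Then $X_0+z^LY$ is the required numeral.

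For (d), shorten in the same way at level $m/2$, still taking $L=E/8$. The result is also a numeral at level $m$, with the same value. ∎

## 5. Complex numbers as cyclotomic integers

Put $J=\lfloor c_2\ell\rfloor$, $s=2^J$ and $P=n/s$, where $c_2\le1/10$ is a positive constant chosen below. Note that $s^5\le n$, and that $s$ depends only on $\ell$. Write $R_s=\mathbb Z[t]$. For odd $u$ modulo $2s$, let $\sigma_u$ be the embedding $t\mapsto\mathbf e(u/(2s))$.

For $m\le s$ and $\alpha\in R_m\otimes\mathbb R$, let $h(\alpha)=\max_u|\sigma_u\alpha|$. The function $h$ is submultiplicative, and Fourier inversion gives

$$\|\alpha\|\le h(\alpha)\le m\|\alpha\|.$$

We use $\xi\in R_s$ to stand for the complex number $\sigma_1\xi$, and call $\xi$ *reduced* if $h(\xi)\le2^{6P}$. A reduced element occupies $O(n)$ bits. Rounding will consist of subtracting a multiple of an element which is very small under $\sigma_1$.

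**Lemma 5.1.** *In time $O(n\ell)$ we can find $\epsilon,\lambda\in R_s$ such that*

$$0<\sigma_{\pm1}\epsilon\le2^{5P-2n},\qquad|\sigma_{\pm1}\lambda|\le s,$$

*and, for $u\ne\pm1$,*

$$2^{3P}\le\sigma_u\epsilon\le2^{5P},\qquad|\sigma_u\lambda-2^{12P}/\sigma_u\epsilon|\le s .$$

**Proof.** Put $G=2^{s^4/2}$. For $0\le j<s$, append to the $j$-th unit vector of $\mathbb Z^s$ two integers within $1$ of $G\cos(\pi j/s)$ and $G\sin(\pi j/s)$. If $Z$ is the matrix formed by the two new columns, the lattice generated has covolume

$$\det(I_2+Z^{\mathsf T}Z)^{1/2}\le1+s(G+1)^2\le2sG^2.$$

By [18] we find a nonzero vector of length at most $2^{s^3+s}$, in time $s^{O(1)}$. Choose $c_2$ so that this time is $O(2^{\ell/2})$.

The first $s$ coordinates of the vector are the coefficients of a nonzero $\alpha\in R_s$ with

$$|\sigma_u\alpha|\le2^{s^3+2s}\quad(u\ne\pm1),\qquad|\sigma_{\pm1}\alpha|\le2^{s^3+2s}/G .$$

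The product of these $s$ upper bounds is $2^{2s^2}$, whereas $\prod_u|\sigma_u\alpha|$ is a positive integer. So each $|\sigma_u\alpha|$ is at least $2^{-2s^2}$ times its upper bound.

Let $\epsilon=(\alpha\bar\alpha)^q$, where $q=2P/s^3$ and the bar denotes $t\mapsto t^{-1}$. For $u\ne\pm1$,

$$4P(1-2/s)\le\lg\sigma_u\epsilon\le4P(1+2/s^2).$$

For $u=\pm1$ these bounds are lowered by $2q\lg G=2n$. Repeated squaring computes $\epsilon$ in time $O(n\ell)$, since the bounds on the operand sizes grow geometrically.

To find $\lambda$, compute all $\sigma_u\epsilon$ to $O(P)$ bits by a Fourier transform. Form $2^{12P}/\sigma_u\epsilon$ for $u\ne\pm1$, take $0$ for $u=\pm1$, and transform back. The exact coefficients are real, by the symmetry $u\mapsto-u$. Round each to an integer, with total error at most $1$. This also takes time $O(n\ell)$. ∎

**Lemma 5.2.** *Suppose that $h(\xi)\le2^{12P}$ and $|\sigma_1\xi|\le2^P$. Given numerals for $\xi,\epsilon,\lambda$, a bounded number of operations of Lemma 4.1 at level $s$ yield a reduced $\xi^*$ with $|\sigma_1\xi^*-\sigma_1\xi|\le2^{-n}$.*

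**Proof.** Write $\xi\lambda=2^{12P}q+\rho$ by Lemma 4.1(b), and put $\xi^*=\xi-\epsilon q$. All these elements have coefficients below $2^{32P}$.

For $u\ne\pm1$ we have $|\sigma_uq-\sigma_u\xi/\sigma_u\epsilon|\le s+sn$. Hence $|\sigma_u\xi^*|\le2sn2^{5P}\le2^{6P}$.

For $u=\pm1$ we have $|\sigma_uq|\le s+sn$. Hence $|\sigma_u\xi^*-\sigma_u\xi|\le2sn2^{5P-2n}\le2^{-n}$. ∎

Conversion between $\xi$ and $\sigma_1\xi$ passes through all the rings $R_m$ with $m\le s$. Operations in the small rings are slower, but their costs form a harmonic series.

**Theorem 5.1.** *Each of the following takes time $O(n\ell\log^2\ell)$.*

*(a) From a complex $x$ of $O(n)$ bits with $|x|\le n$, find a reduced $\xi$ with $|\sigma_1\xi-x|\le2^{-n}$.*

*(b) From a reduced $\xi$, find $\sigma_1\xi$ in binary with error $O(2^{-n})$.*

**Proof.** Put $\epsilon_s=\epsilon$ and $\epsilon_{m/2}=\epsilon_m\epsilon_m'\in R_{m/2}$, the conjugate being that of Lemma 4.1(c). Each conjugate of $\epsilon_m$ is a product of $s/m$ conjugates of $\epsilon$. Thus $\epsilon_1$ is a positive integer, and

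$$h(\epsilon_m)\le2^{5n/m},\qquad 1/\epsilon_m=\epsilon_m'/\epsilon_{m/2}. \tag{5.1}$$

Compute these elements for decreasing $m$, keeping the $\epsilon'_m$ on a stack.

*(a)* First let $x$ be real. For $m=1,2,4,\dots,s$ we construct $W_m\in R_m$ such that

$$x/\epsilon_m\in R_m+2^{-8n/m}W_m+\delta_m,\qquad\|W_m\|\le n2^{8n/m},\qquad h(\delta_m)\le2mn2^{-8n/m}. \tag{5.2}$$

Take $W_1$ to be a nearest integer to $2^{8n}x/\epsilon_1$. Given $W_{m/2}$, move it to level $m$, and use Lemma 4.1(b) twice to write

$$W_{m/2}\,\epsilon'_m=2^{8n/m}q+\rho,\qquad q=2^{8n/m}q^*+W_m .$$

Multiplying the relation for $m/2$ by $\epsilon'_m$ gives the relation for $m$, with

$$\delta_m=\delta_{m/2}\,\epsilon_m'+2^{-16n/m}\rho .$$

By (5.1), $h(\delta_m)\le mn2^{-11n/m}+mn2^{-8n/m}$, which proves (5.2).

At the last level, (5.2) shows that

$$\xi=x-\epsilon\,(2^{-8P}W_s+\delta_s)$$

lies in $R_s$. Since $\|\epsilon\delta_s\|<1/4$, we obtain $\xi$ by rounding the coefficients of $x-2^{-8P}\epsilon W_s$ in ordinary arithmetic. For every $u$,

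$$|\sigma_u\xi-x|\le2sn\,\sigma_u\epsilon .$$

Lemma 5.1 now gives (a), with more than a factor of two to spare in both bounds. For complex $x$, treat the real and imaginary parts separately and use $\sigma_1t^{s/2}=\mathrm i$.

*(b)* Put $\xi_s=\xi$, and let $\xi_{m/2}$ be the even part of $\xi_m\epsilon_m'$. Inductively $h(\xi_m)\le2^{6n/m}$. By (5.1), $\xi_{m/2}/\epsilon_{m/2}$ is the even part of $\xi_m/\epsilon_m$. Therefore

$$\frac{\xi_1}{\epsilon_1}=\frac1s\sum_u\frac{\sigma_u\xi}{\sigma_u\epsilon}.$$

Repeat the computation with $1$ in place of $\xi$, and divide the first resulting integer by the second. The quotient is the mean of the $\sigma_u\xi$ with positive weights $1/\sigma_u\epsilon$. The weights for $u=\pm1$ are equal and at least $2^{2n-5P}$, and the others are at most $1$. So the quotient differs from $\operatorname{Re}\sigma_1\xi$ by at most $2s\,2^{11P-2n}\le2^{-n}$. For the imaginary part, start from $-t^{s/2}\xi$.

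*Running time.* Each of these recursions passes between levels $m=2^j$ and $m/2$ with $O(1)$ operations of Lemma 4.1, on elements whose coefficients are below $2^{32n/m}$. For this step use the schedule $\mathcal S_a$, where $a$ is the largest power of two not exceeding $j$. By (3.4), the total cost is of order

$$\sum_{j=1}^Jn\Big(\frac\ell j+\log\ell\Big)\log\ell=O(n\ell\log^2\ell).$$

The schedule changes $O(\log\ell)$ times, and each change converts $O(1)$ numerals at cost $O(n\ell)$. The stacked $\epsilon'_m$ need no conversion, since each is used with the schedule under which it was formed. The remaining work takes time $O(n\ell)$. ∎

## 6. Long chains of operations

**Definition 6.1.** A *program* is a list of instructions acting on a fixed number of stacks of complex numbers. It has a fixed number of inputs (including any constants) and outputs. An instruction does one of the following:

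* pushes an input;
* moves, copies or discards a top element;
* replaces two top elements by their sum, difference or product;
* replaces a top element $x$ by the principal value of $x^{-1/2}$.

The program is *$A$-bounded* on given inputs if, in exact arithmetic, all values have modulus at most $A$, and every operand of $x^{-1/2}$ has real part at least $1/A$.

Square roots and reciprocals of such operands are available as $x\cdot x^{-1/2}$ and $(x^{-1/2})^2$.

**Theorem 6.1.** *Fix $A$. Given an $A$-bounded program with $k\le\sqrt n$ instructions and inputs of $O(n)$ bits, its outputs can be computed with error at most $2^{-n}$ in time*

$$O\big((k+\log n)\,n\,(\log\log n)^2\big). \tag{6.1}$$

**Proof.** Choose $\ell$ with $2n\le2^\ell<4n$. Put $g=\lceil\lg\ell\rceil$ and $n_i=2^{\ell-g+i}$ for $0\le i\le g$. We run the whole program once for each $i$, using Sections 4 and 5 with $n_i$ in place of $n$. The parameters $s$ and $T$ are the same in all runs.

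In run $i$, the inputs are truncated to $O(n_i)$ bits, and every instruction is executed with local error $O(2^{-n_i})$. The instructions have bounded Lipschitz constants on fixed neighbourhoods of their exact operands, and $k=o(n_0)$. By induction on the number of instructions, every value then has error at most

$$2^{-n_i+O(k)}. \tag{6.2}$$

Each run saves its inverse square roots, in order, as starting values for the next.

Run $0$ uses ordinary arithmetic. Its saved values are converted by Theorem 5.1(a) to numerals for reduced elements, with schedule $\mathcal S_J$. Since $n_0\ell\le2^\ell$, this run takes time $O(kn_0\ell\log^2\ell)=O(kn\log^2\ell)$.

For $i\ge1$, take the schedule of run $i-1$ and insert a radix $2$ as in Lemma 3.3. That lemma carries the saved numerals over to the new schedule without changing their values, and these values are still reduced. Every schedule so obtained has $r_D=s$ and $D=O(\log\ell)$.

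At the start of run $i$, compute numerals for $\epsilon$, $\lambda$, the inputs, and the constants $1$ and $1/2$. This takes time $O(n_i\ell\log^2\ell)$. A sum, difference or product of reduced elements satisfies $h\le2^{12P}$, and here its image under $\sigma_1$ is bounded. Lemmas 4.1 and 5.2 therefore execute it in time $O(n_i\log^2\ell)$, with local error at most $2^{-n_i}$.

For $x^{-1/2}$, read the next saved value $y$. By (6.2) for runs $i-1$ and $i$, it lies within $2^{-n_i/3}$ of the inverse square root of the current operand. Two steps of the quadratically convergent iteration

$$y\leftarrow y+\tfrac12\,y\,(1-xy^2)$$

give local error $O(2^{-n_i})$.

Thus run $i$ takes time $O((k+\ell)n_i\log^2\ell)$, and the sum over $i$ is (6.1). The outputs of the last run are converted to binary by Theorem 5.1(b). Since $n_g\ge2n$, they have the required accuracy by (6.2). ∎

## 7. Upper bounds for the elementary functions

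To apply Theorem 6.1 we need a form of the AGM method in which all values stay bounded. Let

$$\vartheta(q)=\sum_{j\in\mathbb Z}q^{j^2},\qquad\psi(q)=\sum_{j\ge0}q^{j(j+1)} .$$

In the usual notation, $\vartheta=\theta_3$ and $2q^{1/4}\psi=\theta_2$. We use the classical identities

$$\vartheta(q)^2=\vartheta(q^2)^2+4q\,\psi(q^2)^2,\qquad\psi(q)^2=\psi(q^2)\,\vartheta(q^2), \tag{7.1}$$

and, for $0<w<1$,

$$\operatorname{AGM}\big(\vartheta(w^2)^2,\ 4w\,\psi(w^2)^2\big)=\frac{\pi}{2\log(1/w)}. \tag{7.2}$$

See [19, Chapter 2], [16] and [4, Section 4.8].

**Lemma 7.1.** *For complex $w$ with $|4w-1|\le1/16$, the function $L(w)=\pi^{-1}\log(1/w)$ can be computed with error at most $2^{-n}$ in time (1.2).*

**Proof.** Let $K=\lceil\lg n\rceil$, and push $q_j=w^{2^{j+1}}$ on a stack for $0\le j\le K$. Here $|q_0|<1/14$. For $|q|\le1/14$, the series show that $\vartheta(q)^2$, $\psi(q)^2$ and $4w\psi(q)^2$ all lie in the disc $\Delta=\{x:|x-1|\le1/3\}$. Also $\vartheta(q)$ and $\psi(q)$ have positive real parts.

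Replace $\vartheta(q_K)$ and $\psi(q_K)$ by $1$, with error $O(14^{-n})$. Use (7.1), with principal square roots, to work back to $\vartheta(q_0)$ and $\psi(q_0)$. The error grows by a factor at most $2^{O(K)}$.

Starting from the two arguments in (7.2), perform $K$ steps of

$$a_{j+1}=\tfrac12(a_j+b_j),\qquad b_{j+1}=(a_jb_j)^{1/2}.$$

Both $\Delta$ and its image under the logarithm are convex, so the iterates stay in $\Delta$. In particular $\operatorname{Re}(a_jb_j)\ge2/9$. Moreover,

$$|a_{j+1}-b_{j+1}|=\frac{|a_j-b_j|^2}{2\,|\sqrt{a_j}+\sqrt{b_j}|^2}\le\frac3{16}|a_j-b_j|^2 .$$

Hence $a_K$ is within $O(8^{-n})$ of the limit. The convergence is uniform in $w$, so the limit is analytic, and (7.2) holds throughout the given disc. Finally, $1/(2a_K)$ approximates $L(w)$.

This is an $A$-bounded program with $O(\log n)$ instructions, for an absolute constant $A$. The result follows from Theorem 6.1. ∎

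**Theorem 7.1.** *A deterministic multitape Turing machine can compute each of the following, with error at most $2^{-n}$, in time*

$$O\big(n\log n\,(\log\log n)^2\big):$$

* *the constant $\pi$;*
* *$\exp x$, for $x$ in any fixed compact subset of $\mathbb C$;*
* *$\log x$, for $x$ in any fixed compact subset of $\mathbb C\setminus(-\infty,0]$.*

**Proof.** Only $O(n)$ bits of $x$ are needed. With $\delta=2^{-n}$,

$$L(1/4)-L\big((1+\delta)/4\big)=\delta/\pi+O(\delta^2).$$

Thus Lemma 7.1, at precision $2n$, gives $\pi$ with error $O(2^{-n})$.

For $|x-1|\le1/16$ we have $\log x=\pi\,(L(1/4)-L(x/4))$. A bounded number of square roots reduces the general logarithm to this case.

For $|x|\le1/32$, compute $\exp x$ by Newton's iteration

$$y\leftarrow y\,(1+x-\log y),$$

starting from a constant-precision approximation and roughly doubling the precision at each step. The costs form a geometric series. The general exponential follows by dividing $x$ by a fixed power of two and squaring a bounded number of times.

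In each case, increasing $n$ by a constant absorbs the constant in the error. ∎

**Corollary 7.1.** *The bound (1.2) holds for the constant $e$. It also holds for the trigonometric and hyperbolic functions and their inverses, on any compact interval on which they are analytic.*

**Proof.** Each is obtained from a bounded number of complex exponentials, logarithms, square roots and arithmetic operations. ∎

**REMARKS.** The times $t_n(f)$ in [1] refer to relative error. This makes no difference where $f$ is bounded away from zero. Near the zero of $\sin$ at $0$, or of $\log$ at $1$, use the first term of the Taylor series if the argument is within $2^{-n}$ of the zero, and precision $2n$ otherwise.

We have not shown that the elementary functions are linearly equivalent to multiplication. The AGM takes order $\log n$ steps on $n$-bit numbers, so no method which writes out each of its iterates can improve (1.2) by more than a factor of order $(\log\log n)^2$. The constants in our construction are large, and we make no claim for it at practical precisions.
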